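\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\let\mod=\undefined
\DeclareMathOperator{\mod}{mod}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gl}{Glue}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\KGdim}{KGdim}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

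\title[The Krull--Gabriel dimension is finite or undefined]{The Krull--Gabriel dimension of a finite dimensional algebra is finite or undefined}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Krull--Gabriel dimension of a finite dimensional algebra over an algebraically closed field is finite whenever it is defined, as conjectured by Prest. It is then given by the formula conjectured by Schr\"oer.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an algebraically closed field $k$ and a finite dimensional $k$-algebra $\Lambda$. Write $\calC=\Ab(\mod\Lambda)$ for the category of finitely presented functors $\mod\Lambda\to\mod k$. For an ordinal $\alpha$, let $\calC_\alpha$ consist of the objects having finite length modulo $\calC_{<\alpha}=\bigcup_{\beta<\alpha}\calC_\beta$, where $\calC_{<0}=0$. The least $\alpha$ with $\calC_\alpha=\calC$ is the Krull--Gabriel dimension $\KGdim\Lambda$ of Geigle \cite{Geigle}. It is \emph{undefined} if there is no such $\alpha$.

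A basic question is which values occur. The value $0$ characterises finite representation type \cite{Auslander}, and the value $1$ is impossible \cite{Herzog,Kr1998}. Tame hereditary algebras have dimension $2$ \cite{Geigle}, and string algebras provide all larger integers \cite{BP,Sch1}. Bobi\'nski and Krause \cite{BK} studied the same question for perfect complexes.

Two conjectures predict the complete answer. Prest conjectured that $\KGdim\Lambda$ is finite whenever it is defined, and that this happens exactly for domestic algebras; see \cite[9.1.15]{Prest} and \cite[\S1]{LPP}. Schr\"oer \cite{Sch3} conjectured that $\KGdim\Lambda=n\geq2$ if and only if the radical of $\mod\Lambda$ satisfies $\rad^{\omega(n-1)}\neq0=\rad^{\omega n}$. Both are known for string algebras \cite{LPP,Sch2}. Other classes with well understood indecomposable modules are treated in \cite{Pastuszak,Sardar,Skowronski,Wenderlich}. For arbitrary algebras, Krause showed that $\KGdim\Lambda=n$ implies $\rad^{\omega(n+1)}=0$ \cite[8.14]{Kr2001}. We prove the following.

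\begin{maintheorem}
Let $\Lambda$ be a representation-infinite finite dimensional $k$-algebra whose Krull--Gabriel dimension is defined.
\begin{enumerate}
\item The dimension $n=\KGdim\Lambda$ is finite. More precisely, the number $s$ of generic $\Lambda$-modules is finite, and
\[2\leq n\leq 4s+2.\]
\item The ideal $\rad^{\omega(n-1)}$ is non-zero and nilpotent. In particular,
\[\rad^{\omega(n-1)}\neq0\qquad\text{and}\qquad\rad^{\omega n}=0.\]
\end{enumerate}
\end{maintheorem}

Thus no infinite ordinal occurs, and Schr\"oer's conjecture holds for every algebra whose Krull--Gabriel dimension is defined. We do not prove that the dimension is defined for all domestic algebras; see Section~\ref{s:remarks}.

The idea is to recover the combinatorics of strings over an arbitrary algebra. A generic module has a presentation by a matrix pencil, and evaluating this pencil on a module $M$ gives a Kronecker module. Its large indecomposable summands play the role of the powers of a band inside a string. In Sections~\ref{s:pencil} and~\ref{s:cut} we show that they can be cut out of $M$ and replaced by others, with control over morphisms. In Section~\ref{s:routes} we show that they are arranged along \emph{routes}, which generalise the paths in Schr\"oer's bridge quiver \cite{Sch2}.

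The gluing problems that arise are related to bunches of semichains \cite{Bondarenko} and to the triples of Burban and Drozd \cite{BD}. Our use of morphisms modulo a fixed module is in the spirit of \cite{BDZZ}.

\subsection*{Conventions}
Modules are finite dimensional, except for generic modules, points of Ziegler spectra, and modules derived from these. We write $(-)^*$ for the $k$-dual and $[Y]$ for the ideal of maps factoring through $\add Y$. In a Hom-finite Krull--Schmidt category we put
\[\fr_0=\rad,\qquad\fr_{\alpha+1}=\bigcap_{N\geq1}\fr_\alpha^N,\]
and we take intersections at limit ordinals. Thus $\fr_\alpha=\rad^{\omega\alpha}$ for $\alpha\geq1$. The intersection of all $\fr_\alpha$ is $\fr_\infty$. We often use Auslander's \emph{defect formula} \cite[IV.4]{ARS}: a short exact sequence stays exact under $\Hom(X,-)$ if and only if it does under $\Hom(-,\tau X)$.

\section{Krull--Gabriel dimension}

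Each $F\in\calC$ extends to all modules by direct limits. The \emph{points} of the Ziegler spectrum are the indecomposable pure-injective modules, and the sets $(F)=\{U\mid F(U)\neq0\}$ form a basis of its topology. A \emph{generic} module is an infinite dimensional point of finite length over its endomorphism ring. Generic modules are closed points. If $\KGdim\Lambda$ is defined, then $\Lambda$ is tame \cite[8.15]{Kr2001}, and the following facts hold; see \cite{Kr2001,Prest}.

\begin{itemize}
\item[(Z1)] The spectrum is quasi-compact, and its isolated points are the finite dimensional ones. A functor has finite length if and only if it vanishes on all other points, if and only if it vanishes on almost all isolated points.
\item[(Z2)] The points $U$ correspond to the simple objects $F$ of the categories $\calC/\calC_{<\alpha}$, and $\alpha$ is called the \emph{rank} of $U$. We have $F'(U)\neq0$ if and only if $F$ is a subquotient of $F'$ in $\calC/\calC_{<\alpha}$. The only point of rank $\geq\alpha$ in $(F)$ is $U$. If $\calC=\calC_\alpha$ with $\alpha\geq1$, then the points of rank $\alpha$ are generic.
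\item[(Z3)] A closed set without generic modules is a finite set of finite dimensional modules.
\end{itemize}

The next lemma is a form of \cite[8.14]{Kr2001}.

\begin{lemma}\label{l:rad}
Each $F\in\calC_\alpha$ is annihilated by a power of $\fr_\alpha$. In particular, $\fr_\infty=0$ if $\KGdim\Lambda$ is defined.
\end{lemma}

\begin{proof}
This is clear for $\alpha=0$. Let $\alpha\geq1$. By induction $\fr_\alpha$ annihilates $\calC_{<\alpha}$, so we may assume that $F$ is simple modulo $\calC_{<\alpha}$. Take $g\colon M\to M'$ and $h\colon M'\to M''$ in $\fr_\alpha$. Choose $F'\subseteq F$ with $F/F'\in\calC_{<\alpha}$ and $F'(M')$ minimal. Then choose $F''\subseteq F'$ in $\calC_{<\alpha}$ with $F''(M')$ maximal.

If $F''(M')\neq F'(M')$, there are $F''\subseteq F_1\subset F_2\subseteq F'$ with $F_2/F_1$ simple and non-zero at $M'$. One of $F_2$ and $F/F_1$ lies in $\calC_{<\alpha}$, which contradicts our choices. So $F(g)$ has image in $F'(M')=F''(M')$, and $F(hg)=0$.
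\end{proof}

A full dense functor between Hom-finite Krull--Schmidt categories maps $\fr_\alpha^N$ onto $\fr_\alpha^N$. The ideal $\fr_\alpha^N$ of a full subcategory lies in that of the ambient category. Hence the condition $\fr_\infty=0$ passes to full subcategories and to quotients.

\section{Kronecker modules}

Let $B$ be a product of $s$ copies of the Kronecker algebra. Its indecomposable modules will be called \emph{blocks}. We view them as complexes on a disjoint union of $s$ projective lines. Each line gives two \emph{series} of blocks,
\[P_n=\calO(n)\quad\text{and}\quad I_n=\calO(-n-1)[1]\qquad(n\geq0),\]
and each point $\lambda$ gives the series of torsion sheaves $J_n(\lambda)$ of length $n\geq1$. The translation $\tau$ is the twist by $\calO(-2)$, and $\fr_1^3=0$. The infinite dimensional points are the Pr\"ufer modules, the adic modules, and the generic modules $Q_1,\dots,Q_s$.

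We recall the structure of $\calB=\Ab(\mod B)$ from \cite{Geigle} and \cite[\S8.1]{Prest}. The subcategory $\calB_1$ consists of the functors vanishing on all $Q_i$, and evaluation identifies $\calB/\calB_1$ with $(\mod k(x))^s$. A functor in $\calB_1$ has eventually constant dimension along each series. It is finite dimensional on each Pr\"ufer or adic module, and zero on almost all of them.

Let $D$ be a set consisting of $d\geq2$ points on each line, and let $f$ be the canonical section of $\calO(D)$. The \emph{special} blocks are $P_n$ and $I_n$, of \emph{level} $n/d$, and $J_n(\lambda)$ for $\lambda\in D$, of level $n$. A module is special if its blocks are, and its levels are those of its blocks.

Let $c\geq1$. For $\lambda\in D$ put
\[T_{\lambda,+}N=\Hom(N,J_c(\lambda))^*,\qquad T_{\lambda,-}N=\Hom(J_c(\lambda),N).\]
These are modules over $k[t]/t^c$, where $t$ is a local parameter at $\lambda$. We call $\eps=(\lambda,\pm)$ an \emph{end type} and write $TN=(T_\eps N)_\eps$. Maps between such families are always $k[t]$-linear and preserve $\eps$. The blocks with $T_\eps\neq0$ are ordered as follows:
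\begin{align*}
\eps=(\lambda,+)&:\quad P_0<P_1<\dots<J_2(\lambda)<J_1(\lambda),\\
\eps=(\lambda,-)&:\quad J_1(\lambda)<J_2(\lambda)<\dots<I_1<I_0.
\end{align*}
On those of level $\geq c$, the value of $T_\eps$ is free of rank one. Two special blocks are \emph{far apart} if they lie in different series or their levels differ by at least $c$. The following facts are read off from the morphisms between sheaves on a line.

\begin{itemize}
\item[(T1)] If $N$ and $N'$ are far apart, then $T\Hom(N,N')$ is the direct sum of the spaces $\Hom(T_\eps N,T_\eps N')$ over all $\eps$ at which $N<N'$.
\item[(T2)] For blocks of level $\geq c$, the space $T\Hom(N,N')$ is unchanged, in standard bases, when both levels are raised by $c$.
\item[(T3)] If $N$ is a block of level $\geq c$, an endomorphism of $N^m$ acts modulo $t$ by the same matrix on all non-zero $T_\eps N^m$.
\end{itemize}

Let $\fJ_c$ be the ideal of all maps $h$ with $Th=0$.

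\begin{lemma}\label{l:J}
We have $\fJ_{c+c'}\subseteq\fJ_c\fJ_{c'}$. Each $F\in\calB_1$ is annihilated by $\fJ_c$ when $D$ and $c$ are large enough.
\end{lemma}

\begin{proof}
Let $h\in\fJ_c$ be a map between blocks. If one of them is non-special, or if $h$ goes from some $P_n$ to some $I_m$, then $h$ factors through non-special blocks. The identity of such a block lies in every $\fJ_{c'}$. In the other cases $h$ is a multiple of $f^c$. This gives the first claim.

The functor $F$ is generated by finitely many elements $v\in F(X)$, with $X$ a block. If $X$ is regular or preinjective, then $\fJ_c(X,-)=0$ for large $D$ and $c$. If $X=P_n$, every map in $\fJ_c(X,-)$ factors through $f^c\colon X\to X(cD)$. The direct limit of these maps over all $D$ and $c$ is $X\to Q_i$. So they eventually annihilate $v$.
\end{proof}

\begin{lemma}\label{l:image}
Let $C\colon\mod B\to\mod B$ be a functor whose underlying functor to vector spaces is finitely presented. If $C(Q_i)\in\Add Y_0$ for a module $Y_0$ and all $i$, then only finitely many blocks occur in the modules $C(N)$.
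\end{lemma}

\begin{proof}
Choose $F\in\calB$ vanishing on $Y_0$ and on no $Q_i$. Then $FC\in\calB_1$. Let $U$ be one of the finitely many infinite dimensional points with $FC(U)\neq0$. Since $FC(U)$ is finite dimensional, $F$ has finite length modulo the functors vanishing on $C(U)$, and its simple factors there have finite dimensional endomorphism rings. As $\End Q_i=k(x)$, the closed set defined by $C(U)$ contains no $Q_i$.

So there is $F'\in\calB$ vanishing on no $Q_i$ such that $F'C$ vanishes on all infinite dimensional points. By (Z1), $F'C$ vanishes on almost all blocks. By (Z3), $F'$ vanishes on only finitely many.
\end{proof}

\begin{lemma}\label{l:cancel}
Let $Y$ be the sum of the special blocks of level at most an integer $y\geq1$. Let $0\to N\xrightarrow{\iota}N'\to W\to0$ be exact under $\Hom(Y,-)$. Then $\iota\gamma\in[Y]$ implies $\gamma\in[Y]$.
\end{lemma}

\begin{proof}
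Let $X\notin\add Y$ be a block, and let $X'\in\add Y$ be the kernel of $f^y$ on $X$. Resolving $X/X'$ by $P_{yd}$ and $P_{yd-1}$ gives a sequence
\[0\to P_{yd-1}^{\,u}\to X'\oplus P_{yd}^{\,v}\to X\to0\]
which is exact under $\Hom(Y,-)$. So every module $X$ has an $\add Y$-resolution $0\to Y_1\to Y_0\to X\to0$. Then $[Y](Z,X)$ is the cokernel of the injection $\Hom(Z,Y_1)\to\Hom(Z,Y_0)$. By the horseshoe lemma, $[Y](Z,-)$ is exact on the given sequence.
\end{proof}

A sequence $0\to N\to N'\to W\to0$ is \emph{$\ell$-deep} if every map from $N$ to a non-special block, or to a block of level $\leq\ell$, extends to $N'$. This property is preserved by pushouts. Suppose it holds, and let $X$ be a block which is non-special or has level $\leq\ell-1$. Then all maps $X\to W$ lift, by the defect formula. Moreover, the multiplicity of $X$ is additive on the sequence, as one sees from the minimal right almost split map to $X$. If $\ell\geq c$, then $T$ is exact on the sequence.

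\begin{lemma}\label{l:divide}
Let $\zeta\in\Ext^1(W,N)$ be $2a$-deep, with $W$ special of levels $>2a$. Then $\zeta$ is the pullback of an $a$-deep sequence along $f^a\colon W\to W(aD)$.
\end{lemma}

\begin{proof}
The components of $\zeta$ at preprojective blocks of $N$ of level $\leq a$ vanish, so we may omit these blocks. View $\zeta$ as a linear form on $\Hom(N,\tau W)$. It vanishes on the maps into the kernel of $f^{2a}\colon\tau W\to\tau W(2aD)$, since this kernel has levels $2a$. Hence $\zeta=\zeta'f^{2a}$ for some $\zeta'$.

We check that $u\zeta'f^a=0$ for each relevant map $u\colon N\to X$. If $X$ is preprojective of level $\leq a$, then $u=0$. If $X$ is preinjective of level $\leq a$, then $\Ext^1(W(aD),X)=0$. If $X$ is regular of level $\leq a$, then $\Ext^1(f^a,X)=0$. If $X$ is non-special, then $\Ext^1(f^a,X)$ is bijective and $u\zeta=0$.
\end{proof}

\begin{lemma}\label{l:approx}
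Let $\ell\geq c$ be an integer, and let $N$ be special of levels $\geq\ell+c$. There is an $\ell$-deep monomorphism $\iota\colon N\to N'$, with $N'$ special of levels $\geq\ell$, having the following property. For each special $L$ of levels $\geq\ell+c$ and each $\varphi\colon TL\to TN$, there is $\gamma\colon L\to N'$ with $T\gamma=T(\iota)\varphi$.
\end{lemma}

\begin{proof}
We may assume that $N$ is a block. Take a left approximation of $N$ by sums of $I_{\ell d}$ and the $J_\ell(\lambda)$, $\lambda\in D$. If $N$ is preprojective, add the component $f^c\colon N\to N(cD)$. The resulting map is an $\ell$-deep monomorphism. By (T1), $T(\iota)$ has non-zero components only in the $T_{\lambda,+}J_\ell(\lambda)$ and the $T_{\lambda,-}I_{\ell d}$. Now (T1) provides $\gamma$.
\end{proof}

\section{Generic modules and pencils}\label{s:pencil}

In this section and the next, $\Lambda$ is tame. We use the following results of Crawley-Boevey \cite[\S\S4--5]{CB}. Each generic module has the form $G=H\otimes k(x)$, where $H$ is a $\Lambda$-$k[x,h^{-1}]$-bimodule which is free of finite rank on the right. One can choose $H$ so that $H\otimes-$ preserves indecomposables and almost split sequences, and reflects isomorphism classes. By generic freeness, each $F\in\calC$ satisfies
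\begin{equation}\label{e:generic}
\dim_kF\bigl(H\otimes k[x]/(x-\mu)^q\bigr)=q\dim_{k(x)}F(G)
\end{equation}
for almost all $\mu\in k$ and all $q$.

Fix distinct generic modules $G_1,\dots,G_s$. After adding generators, we can present $G_i$ as the cokernel of a pencil
\[x\alpha_i-\beta_i\colon\Lambda^{p_i}\otimes k(x)\to\Lambda^{q_i}\otimes k(x),\]
where $\alpha_i,\beta_i$ are matrices over $\Lambda$. Applying $\Hom_\Lambda(-,M)$ to the pairs $(\alpha_i,\beta_i)$ defines an exact functor
\[\Phi\colon\mod\Lambda\to\mod B.\]
It has a left adjoint $\Psi$ with unit $\eta\colon\mathrm{id}\to\Phi\Psi$, and a right adjoint $\Psi'$ with counit $\eta'\colon\Phi\Psi'\to\mathrm{id}$. These functors are finitely presented, and the adjunctions extend to all modules. We have $\Psi Q_i=G_i$. The module $\Psi'Q_i$ is the kernel of the Nakayama functor applied to the pencil. So, over $\Lambda\otimes k(x)$, it is the sum of $\tau G_i$ and an injective module.

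We say that a $B$-module $W$ \emph{occurs} if it is a summand of some $\Phi M$. By adjunction, $\eta_W$ is then a split monomorphism.

\begin{lemma}\label{l:generic}
There is a $B$-module $Y_0$ such that the following holds over $k(x)$ for all $i$.
\begin{enumerate}
\item The map $\eta_{Q_i}$ is a split monomorphism with cokernel in $\add(Y_0\otimes k(x))$.
\item There is a split epimorphism $\theta\colon\Psi'Q_i\to\Psi Q_i$ such that $\Phi\theta-\eta\eta'$ lies in $[Y_0\otimes k(x)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For almost all $\mu$, the functor $\Psi$ preserves the almost split sequences of the tube at $\mu$. By adjunction, the multiplicity of $J_q(\mu)$ in $\Phi M$ is then that of $\Psi J_q(\mu)$ in $M$. The families of two distinct generic modules share only finitely many modules of each dimension, by \eqref{e:generic}. So, for almost all $\mu$, the module $\Phi\Psi J_1(\mu)$ has exactly one regular block outside a fixed finite set of tubes, namely $J_1(\mu)$. Decomposing $\Phi G_i$ over $k(x)$ and specialising $x$ gives (1).

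Almost all specialisations of $G_i$ and $\tau G_i$ are isomorphic, so $G_i\cong\tau G_i$. Let $\theta$ be the resulting projection $\Psi'Q_i\to G_i$. The module $\Phi\Psi'Q_i$ is the sum of one copy of $Q_i$ and blocks defined over $k$. The counit is a split epimorphism at $Q_i$, because the projection $\Phi G_i\to Q_i$ factors through it. Thus $\Phi\theta$ and $\eta\eta'$ both induce non-zero scalars between the summands $Q_i$. Rescaling $\theta$ gives (2).
\end{proof}

\begin{lemma}\label{l:theta}
If $D$ and $c$ are large enough, each $h\colon N\to N'$ in $\fJ_c$ has the following properties.
\begin{enumerate}
\item It factors through some $\Phi M$.
\item There is $\theta_h\colon\Psi'N\to\Psi N'$ with $\Phi\theta_h\equiv\eta h\eta'$ modulo $[Y_0]$.
\item The map $\Psi h$ factors through a map $\theta_{h'}$ as in \textup{(2)}, for some $h'\colon N''\to N'$.
\end{enumerate}
\end{lemma}

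\begin{proof}
A morphism $\rho\colon F\to F'$ in $\calB/\calB_1$ is represented by a map $F_1\to F'/F_0'$ with $F/F_1$ and $F_0'$ in $\calB_1$. If $\rho$ is $\Lambda$-linear or $B$-linear, so is a suitable representative. By Lemma~\ref{l:J}, for large $D$ and $c_0$ the map
\[\rho[h_2,h_1]=F'(h_2)\,\rho\,F(h_1)\]
is well defined for composable $h_1,h_2\in\fJ_{c_0}$. If $\rho$ is a natural transformation, this map is $\rho F(h_2h_1)$. For any finite list of morphisms and large $D$ and $c_0$, the construction is additive in $\rho$, and naturality gives
\[\rho'[h_4,h_3]\circ\rho[h_2,h_1]=(\rho'\rho)[h_4h_3,h_2h_1].\]

Lemma~\ref{l:generic} provides three identities in $\calB/\calB_1$: the map $\eta$ has a retraction, $\Phi\theta-\eta\eta'$ factors through a functor with values in $\add Y_0$, and $\theta$ has a section. For $c\geq6c_0$, the map $h$ is a product of six maps in $\fJ_{c_0}$. The three identities then give (1), (2) and (3).
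\end{proof}

We now make some choices. By Lemma~\ref{l:image}, there is a module $Y$ such that $\add Y$ contains $Y_0$ and all cokernels of $\eta$. We take $Y$ of the form in Lemma~\ref{l:cancel}, with respect to some set $D_0$.

Call a map $g$ of $\Lambda$-modules \emph{null} if $\Phi g\in[Y]$, and call a module null if its identity is. The null maps starting at $\Psi'Y$ form the kernel of
\[\Hom_\Lambda(\Psi'Y,-)\to\Hom_B(\Phi\Psi'Y,\Phi-)/[Y],\]
which is finitely generated. So they all factor through one null map $\Psi'Y\to X_1$.

Choose $D\supseteq D_0$ and $c$ as in Lemma~\ref{l:theta}, and an integer $a>c$, such that
\[Y\oplus\Phi(\Lambda^*\oplus\tau\Psi Y\oplus\tau X_1)\]
is special of levels $\leq a-1$. Every sufficiently large $D$ is allowed.

For each $\Lambda$-module $M$, write $\Phi M=\ov M\oplus Y_M$, where $Y_M\in\add Y$ and $\ov M$ has no block in $\add Y$. Then $g\colon M\to M'$ has a component $\ov g\colon\ov M\to\ov{M'}$. A map $\ov M\to\ov{M'}$ is \emph{liftable} if it is congruent modulo $[Y]$ to some $\ov g$. Liftable maps are closed under sums and composition, and they have the following properties.

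\begin{itemize}
\item[(L1)] Every $\gamma\in\fJ_c$ is liftable, by the composite $M\to\Psi'\ov M\xrightarrow{\theta_\gamma}\Psi\ov{M'}\to M'$.
\item[(L2)] If $W$ occurs and has no block in $\add Y$, then $\ov{\Psi W}=W$. By adjunction, all maps $W\to\ov M$ are then liftable.
\item[(L3)] If $M$ is indecomposable, each liftable endomorphism of $\ov M$ is invertible or nilpotent. If there are mutually inverse liftable maps between $\ov M$ and $\ov{M'}$, then $M\cong M'$ up to null summands.
\end{itemize}

In particular, let $M$ be indecomposable and suppose $\ov M$ has a non-special block $N$. The projection onto $N$ lifts to a map factoring through $\Psi N$. So $\ov M=N$, and $M$ is a summand of $\Psi N$.

\begin{lemma}\label{l:push}
Let $\zeta\colon0\to\ov M\xrightarrow{\iota}N\to W\to0$ be $a$-deep, and suppose that $W$ occurs. Let $M_\zeta$ be the pushout of $M\leftarrow\Psi\ov M\to\Psi N$. Then
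\begin{equation}\label{e:push}
0\to M\to M_\zeta\to\Psi W\to0
\end{equation}
is exact, also under $\Hom(X_1,-)$. Its image under $\Phi$ is the sum of $\zeta$ and a split sequence in $\add Y$. In particular, $\ov{M_\zeta}=N$.
\end{lemma}

\begin{proof}
A map $M\to X$ extends to $M_\zeta$ if and only if $\ov M\to\Phi X$ extends to $N$. Taking $X=\Lambda^*$ shows that \eqref{e:push} is exact. By the defect formula, it is exact under $\Hom(\Psi Y\oplus X_1,-)$.

Adjunction gives a morphism from $\zeta$ to the image of \eqref{e:push} under $\Phi$. Its outer components are split monomorphisms with complements $Y_M$ and $Y'\in\add Y$. The inclusion $Y'\to\Phi\Psi W$ lifts to $\Phi M_\zeta$, again by adjunction. This gives the decomposition. Finally, $N$ has no block in $\add Y$ as long as $W$ has none, since multiplicities are additive. We only use the lemma for such $W$, and the last assertion refers to this case.
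\end{proof}

\begin{lemma}\label{l:occur}
All special blocks of sufficiently large level occur.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:theta}(1) to $f^c\colon N\to N(cD)$, for blocks $N$ of large level. This shows that each special series has occurring blocks of arbitrarily large level. For levels $>a$ and $w\geq u+2$, there are $a$-deep sequences
\begin{gather*}
0\to P_u\to P_{u+1}\oplus P_{w-1}\to P_w\to0,\qquad
0\to I_w\to I_{w-1}\oplus I_{u+1}\to I_u\to0,\\
0\to J_u(\lambda)\to J_{u-1}(\lambda)\oplus J_{u+1}(\lambda)\to J_u(\lambda)\to0.
\end{gather*}
By Lemma~\ref{l:push}, the successor of an occurring block of level $>a$ also occurs.
\end{proof}

We increase $a$ so that all special blocks of level $>a$ occur. Call $\zeta\in\Ext^1(W,-)$ \emph{admissible} if it is $2a$-deep and $W$ is special of levels $>2a$.

\begin{proposition}\label{p:descent}
Let $\zeta\colon0\to\ov M\xrightarrow{\iota}N\to W\to0$ be admissible, and identify $N$ with $\ov{M_\zeta}$. Let $Z$ be a $\Lambda$-module.
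\begin{enumerate}
\item A map $\gamma\colon N\to\ov Z$ is liftable if $\gamma\iota$ is.
\item A map $\gamma\colon\ov Z\to\ov M$ is liftable if $\iota\gamma$ is.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) As a map to $\Phi Z$, we have $\gamma\iota=\Phi g|_{\ov M}+\nu$ with $g\colon M\to Z$ and $\nu\in[Y]$. Since $\zeta$ is deep, $\nu=\nu'\iota$ with $\nu'\in[Y]$. Then $g$ and $\gamma-\nu'$ define a map from the pushout, and it lifts $\gamma$.

(2) Let $g\colon Z\to M_\zeta$ lift $\iota\gamma$. The composite $\nu\colon Z\to M_\zeta\to\Psi W$ is null. Put $h=f^a\colon W\to W(aD)$. By Lemma~\ref{l:theta}, we have $\Psi h=\theta_{h'}u$ with $u\colon\Psi W\to\Psi'N''$. The adjoint of $u\nu$ lies in $[Y]$. So $u\nu$ factors through $\Psi'\beta$ for some $\beta\colon Y^m\to N''$. The map $\theta_{h'}\Psi'\beta$ is null, because its image under $\Phi$ is congruent to $\eta h'\beta\eta'$. Hence $\Psi(h)\nu$ is the composite of a null map $Z\to X_1^m$ and a map $X_1^m\to\Psi(W(aD))$.

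By Lemma~\ref{l:divide}, $\zeta$ is the pullback along $h$ of an $a$-deep sequence $\zeta'$, say with monomorphism $\iota'$. By Lemma~\ref{l:push}, $\Psi(h)\nu$ has a null lift $Z\to M_{\zeta'}$. Subtract this lift from $Z\to M_\zeta\to M_{\zeta'}$. We obtain $g_1\colon Z\to M$ with $\iota'(\gamma-\ov{g_1})\in[Y]$. Lemma~\ref{l:cancel} shows that $g_1$ lifts $\gamma$.
\end{proof}

The construction of $M_\zeta$ can be reversed.

\begin{lemma}\label{l:kernel}
Let $\zeta\colon0\to L\to N\xrightarrow{\pi}W\to0$ be admissible, with $L$ special of levels $>2a$. Suppose that $\ov Z=S\oplus N$ and that $(0,\pi)\colon\ov Z\to\ov{\Psi W}$ is liftable. Then there is a module $M$ with $\ov M=S\oplus L$ such that $M_{\mathrm{id}_S\oplus\zeta}$ is the sum of $Z$ and a null module. This identification induces the identity of $S\oplus N$ modulo $[Y]$.
\end{lemma}

\begin{proof}
Let $g\colon Z\to\Psi W$ be a lift, and let $u\colon\Psi N\to Z$ be adjoint to the inclusion. The adjoint of $\nu=gu-\Psi\pi$ lies in $[Y]$. Lemma~\ref{l:push}, applied to $\Psi L$, shows that maps from $Y$ lift along $\Phi\Psi\pi$. Hence $\nu=\Psi(\pi)\nu'$ with $\nu'$ null.

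Let $p\colon\Psi N\to Z_0$ be the projection onto a maximal null summand. Replace $Z$, $u$, $g$ by $Z\oplus Z_0$, $(u,p)$, $(g,-\nu|_{Z_0})$. We can then take $\nu'$ to vanish on $Z_0$, so that $\nu'$ is radical. As $gu=\Psi(\pi)(1+\nu')$, the map $\Psi\pi$ factors through $g$. So $g$ is onto, and maps from $Y$ lift along $\Phi g$. Put $M=\ker g$.

We can now split off from $\Phi g$ the complement of $W$ in $\Phi\Psi W$. What remains is a map $\pi+\nu_1\colon\ov Z\oplus Y'\to W$ with $Y'\in\add Y$ and $\nu_1\in[Y]$. Write $\nu_1=\pi\nu_2$ with $\nu_2\in[Y]$ mapping into $\ov Z$. Then $1+\nu_2$ is invertible. So $\Phi$ takes $0\to M\to Z\to\Psi W\to0$ to the sum of $\mathrm{id}_S\oplus\zeta$ and a split sequence in $\add Y$, up to an isomorphism congruent to the identity modulo $[Y]$. The induced map from the pushout to $Z$ is invertible by the five lemma.
\end{proof}

\section{Cutting and gluing}\label{s:cut}

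An \emph{expansion} $M\to M_1$ is a finite composite of maps $M\to M_\zeta$ with $\zeta$ admissible. It comes with a map $\iota\colon\ov M\to\ov{M_1}$. We call $\varphi\colon T\ov Z\to T\ov M$ \emph{realisable} if $T(\iota)\varphi=T\gamma$ for some expansion of $M$ and some liftable $\gamma\colon\ov Z\to\ov{M_1}$.

\begin{lemma}\label{l:real}
\begin{enumerate}
\item Realisable maps are closed under composition and linear combinations.
\item A map $\gamma\colon\ov Z\to\ov M$ is liftable if and only if $T\gamma$ is realisable.
\item Let $W$ and a summand $N$ of $\ov M$ be special of levels $\geq4a$. Then every map $T\ov{\Psi W}=TW\to TN\subseteq T\ov M$ is realisable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take an expansion $\iota$ of $M$ and a liftable map $\gamma\colon\ov M\to\ov Z$. Pushing the admissible sequences out along $\gamma$ gives an expansion $\iota'$ of $Z$ and a map $\gamma'$ with $\gamma'\iota=\iota'\gamma$. By Proposition~\ref{p:descent}(1), $\gamma'$ is liftable. This gives closure under composition. Taking for $\gamma$ a second expansion shows that any two realisable maps to $T\ov M$ admit a common expansion.

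(2) If $T(\iota\gamma)=T\gamma'$ with $\gamma'$ liftable, then $\iota\gamma$ is liftable by (L1). Now apply Proposition~\ref{p:descent}(2). The converse is clear.

(3) Combine (L2) with Lemma~\ref{l:approx} for $\ell=2a+1$.
\end{proof}

The next result replaces the large blocks of $\ov M$ by others.

\begin{proposition}\label{p:surgery}
Let $\ov M=S\oplus L$, let $L$ and $L'$ be special of levels $\geq6a$, and let $j\colon TL\to TL'$ be an isomorphism.
\begin{enumerate}
\item There is a module $M'$ with $\ov{M'}=S\oplus L'$ such that $\mathrm{id}\oplus j$ and its inverse are realisable. It is unique up to null summands.
\item Let $F\in\calC$ vanish on the null modules. If the levels of $L$ and $L'$ exceed a bound depending only on $F$, then
\[\dim F(M)-\dim F(\Psi L)=\dim F(M')-\dim F(\Psi L').\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $\ell\geq4a+1$ such that the levels of $L$ and $L'$ are at least $\ell+c$. Lemma~\ref{l:approx} gives $\ell$-deep monomorphisms $\iota_1\colon L\to N_1$ and $\iota_2\colon L'\to N_2$. It also gives maps $\gamma_1\colon L'\to N_1$ and $\gamma_2\colon L\to N_2$ with $T\gamma_1=T(\iota_1)j^{-1}$ and $T\gamma_2=T(\iota_2)j$. Put $N=N_1\oplus N_2$. The monomorphisms
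\[\iota=(\iota_1,\gamma_2)\colon L\to N,\qquad\iota'=(\gamma_1,\iota_2)\colon L'\to N\]
are $\ell$-deep, and $T\iota=T(\iota')j$. Their cokernels $\pi\colon N\to W$ and $\pi'\colon N\to W'$ are special of levels $>4a$, by additivity of multiplicities.

Let $Z$ be the expansion of $M$ along $\iota$. The map $T\pi'$ is the composite of $T\pi$ with a map $TW\to TW'$. By Lemma~\ref{l:real}, $\pi'$ is liftable. By Lemma~\ref{l:kernel}, $Z$ is, up to a null summand, the expansion of some $M'$ along $\iota'$.

Since $TW$ is free, $T\pi$ has a section $\sigma$, which is realisable. Hence so is $1-\sigma T\pi$. By the definition of realisability, so is the corresponding retraction $T\ov Z\to T\ov M$. The same holds for $M'$. Composing these retractions with the two expansions gives $\mathrm{id}\oplus j$ and its inverse. Uniqueness follows from Lemma~\ref{l:real}(2) and (L3).

(2) The functor $F$ has a finite resolution by functors $\Hom(X,-)$. Take $\ell$ larger than the levels of the special blocks of the modules $\Phi\tau X$ involved. As in Lemma~\ref{l:push}, each $\Hom(X,-)$ is exact on the sequences \eqref{e:push} coming from $\ell$-deep sequences. So $\dim F$ is additive on them. Apply this to the expansions of $M$ and $\Psi L$ along $\iota$, and of $M'$ and $\Psi L'$ along $\iota'$.
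\end{proof}

We now forget the large blocks altogether. An \emph{end category} is a Krull--Schmidt $k$-category $\calK$ with a faithful linear functor $X\mapsto(X_\eps)_\eps$ to families of free $k[t]/t^c$-modules of finite rank. We say that $X$ has $\rk X_\eps$ \emph{ends} of type $\eps$. For each $\eps$ we require an object with exactly one end, of type $\eps$. We fix one and call it the \emph{cap}.

Fix a lower bound $\geq c$ for the levels. The objects of $\Gl(\calK)$ are the triples consisting of $X\in\calK$, a special module $L$ respecting this bound, and an isomorphism $(X_\eps)\cong TL$. The morphisms are those morphisms of $\calK$ which have the form $T\gamma$.

Fix an integer $n\geq6a$, and consider the modules $M$ with $\ov M$ special. Write $\ov M=S\oplus L$, with $S$ of levels $\leq n$ and $L$ of levels $>n$. At each $\eps$, the blocks of level $>n$ form an interval in the order. Let $S_\eps$ be the part of $S$ after this interval. We obtain filtrations
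\[T_\eps S_\eps\subseteq T_\eps(S_\eps\oplus L)\subseteq T_\eps\ov M.\]
Call a map $T\ov M\to T\ov{M'}$ \emph{triangular} if it preserves these filtrations and its component $TS\to TS'$ has the form $T\gamma$. By (T1), triangular maps are closed under composition.

The maps $TL\to TL'$ induced by realisable triangular maps form a category, whose idempotent completion we denote by $\calK_n$. It is an end category: by Lemma~\ref{l:real}(3), the modules $\Psi J_m(\lambda)$ with $m>n$ split into two one-ended objects. In $\Gl(\calK_n)$ we allow levels $\geq n+c$.

We say that $M$ has a \emph{gap at $n$} if $\ov M$ is special and has no level strictly between $n$ and $n+c$. For two such modules, (T1) gives the following.
\begin{itemize}
\item[(G)] A map $T\ov M\to T\ov{M'}$ has the form $T\gamma$ if and only if it is triangular and its component $TL\to TL'$ has this form.
\end{itemize}

\begin{proposition}\label{p:gap}
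The assignment $M\mapsto(M,L,\mathrm{id})$ is a full dense functor from the modules with a gap at $n$ to $\Gl(\calK_n)$.
\end{proposition}

\begin{proof}
By (T1), maps in $[Y]$ induce zero on $TL$, so we have a functor. It is full by (G) and Lemma~\ref{l:real}(2).

Let $(X,L')$ be an object of $\Gl(\calK_n)$, and write $X\oplus X''=M$ in $\calK_n$. For a special module of levels $\geq c$, the number $\rk T_{\lambda,+}-\rk T_{\lambda,-}$ is constant on each line, and this is the only restriction on the ranks. The restriction holds for $M$ and $X$, hence for $X''$. So $X''$ underlies an object $(X'',L'')$. By Proposition~\ref{p:surgery}, the sum $(X,L')\oplus(X'',L'')$ lies in the image. Since idempotents lift along full functors, so does $(X,L')$.
\end{proof}

\section{Routes}\label{s:routes}

In this section $\calK$ is an end category such that $\fr_\infty=0$ in $\Gl(\calK)$. Let $w(L)$ be the maximal number of blocks of $L$ whose levels differ pairwise by at least $6$. Our aim is the following.

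\begin{theorem}\label{t:routes}
Let $(X,L)$ be indecomposable in $\Gl(\calK)$. There is an integer $q$ with $1\leq q\leq4s+1$ such that
\begin{enumerate}
\item $L$ has at most $6q$ blocks, and $w(L)\leq q$;
\item every power of $\fr_{q-1}$ in $\Gl(\calK)$ contains a map which is non-zero modulo $t$.
\end{enumerate}
\end{theorem}

We glue one series at a time, taking the regular series last. This gives categories $\calK^0=\calK,\calK^1,\calK^2,\dots$ of partial gluings. An object of $\calK^{j+1}$ consists of $X\in\calK^j$, a sum $V$ of blocks from the next series, and the following data for each end type $\eps$ of that series.
\begin{itemize}
\item For a series $P_n$: an epimorphism $X_\eps\to T_\eps V$, whose kernel is the new $X_\eps$.
\item For a series $I_n$: a monomorphism $T_\eps V\to X_\eps$, whose cokernel is the new $X_\eps$.
\item For a series $J_n(\lambda)$: an isomorphism $X_\eps\cong T_\eps V$. The new $X_\eps$ is zero.
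\end{itemize}
The morphisms are those of $\calK^j$ which are compatible with $T\gamma$ for some $\gamma\colon V\to V'$. By (T1), the last category is $\Gl(\calK)$.

A \emph{flagged} object of $\calK^j$ has on each $X_\eps$ a finite filtration, indexed by rational numbers, with free subquotients. Flagged objects form a Krull--Schmidt category. Refining the flags preserves indecomposability.

\begin{lemma}\label{l:two}
An indecomposable flagged object $y$ of $\calK^j$ has at most two ends.
\end{lemma}

\begin{proof}
Refine the flags to full flags, with subquotients $z_1,z_2,\dots$, and suppose there are at least three. Let $V$ be a vector space with three flags of length four. Refine the flags of $y\otimes V$ by putting the $i$th flag on $z_i\otimes V$ for $i=1,2,3$.

Glue each resulting subquotient to copies of one regular block, and cap the opposite ends of these blocks. Choose the blocks far apart, independently of $V$, and so that their order matches the flags. Also choose those attached at a type $(\lambda,+)$ shorter than those attached at a type $(\lambda,-)$. This gives an object $Z(V)$ of $\Gl(\calK)$.

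By (T1), a morphism $Z(V)\to Z(V')$ induces a flagged morphism $y\otimes V\to y\otimes V'$. Since $\End y$ is local, it acts on all $z_i\otimes V$ modulo $t$ by the same map $A\colon V\to V'$. So $A$ preserves the three flags. It depends functorially on the morphism. Conversely, every $A$ preserving the flags arises in this way: use $1\otimes A$, and the associated graded maps on the caps.

Hence $\fr_\infty=0$ in the category of spaces with three flags of length four. But this category is strictly wild, so it contains the module category of a tubular algebra, where $\fr_\infty\neq0$ \cite[5.2]{Ringel}.
\end{proof}

A \emph{connector} is an indecomposable flagged object with two ends. It is a \emph{double} of type $\eps$ if both ends have type $\eps$. In that case we may assume that its flag is a line.

Let $X$ be a flagged object of $\calK^j$. Fix $\eps$ and one index of the flag, and call the corresponding subquotient of $X_\eps$ \emph{active}. Put $R=k[[t]]$ and $K=k((t))$. Write the active part as $A/t^cA$ with $A$ free over $R$. Let $\Gamma\subseteq\End_RA$ be the preimage of the image of $\End X$.

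\begin{lemma}\label{l:local}
\begin{enumerate}
\item If $\calK^j$ has no double of type $\eps$, then $\Gamma$ is the stabiliser of a flag in $A/tA$. Its steps correspond to the isomorphism classes of indecomposable summands of $X$ with an active end.
\item If $\calK^j$ has a double of type $\eps$, there is a $\Gamma$-stable lattice $A'\subseteq A$ with $t\End_RA'\subseteq\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each indecomposable summand has at most one active end. Take two summands $x,y$ which have one, and a map $\alpha$ between their active parts. Refine the flag of $x\oplus y$ by the graph of $\alpha$. The result decomposes, so the graph is the active part of a summand $x'$ of $x\oplus y$. One of the projections $x'\to x$ and $x'\to y$ is invertible. So either $\alpha$ is induced by a morphism, or $\alpha$ is invertible and $\alpha^{-1}$ is induced. Thus all multiples of $t$ are induced, and the summands are totally preordered by the existence of a morphism inducing a unit. Summands which are equivalent in this preorder are isomorphic.

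(2) We lift the active parts and their flags to $R$, and equip morphisms with $R$-linear lifts. Idempotents lift, so the Krull--Schmidt property and Lemma~\ref{l:two} persist. Let $e$ be a double with both ends active, together with its line. Identify the quotient of its active part by this line with $R$. Regard $X$ as an object with the zero subspace in place of the line. Morphisms $e\to X$ and $X\to e$ then give vectors in $A$ and linear forms on $A$, which we call \emph{induced}. Let $A'$ be the $R$-span of the induced vectors. It is $\Gamma$-stable and contains $t^cA$.

It suffices to show that all vectors of $A'$, and all forms $\alpha\colon A'\to tR$, are induced. For this we may assume that $X$ is indecomposable and $A\neq0$. Refine $X\oplus e$ by any subspace of $KA\oplus K$. The result decomposes by Lemma~\ref{l:two}. Its two summands are the graphs of a morphism $X\to e$ and a morphism $e\to X$.

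First take the graph of $\alpha$ as the subspace. This hyperplane contains one of the two summands. So $\alpha$ is induced, or $\alpha(v)=1$ for an induced vector $v$. The latter is impossible.

Next take the line through $(v,1)$, where $v\in tA'$. It lies in one of the summands. So $v$ is induced, or $\beta(v)=1$ for an induced form $\beta$. The latter is impossible, since $\beta(A)\subseteq R$. Thus the induced vectors form a $k$-subspace which contains $tA'$ and spans $A'$ over $R$. It equals $A'$.
\end{proof}

Call $\eps$ \emph{live} if some connector of $\calK$ has an end of type $\eps$, and \emph{dead} otherwise. For dead $\eps$, let $p_\eps\leq\infty$ be the number of isomorphism classes of objects of $\calK$ with a single end, of type $\eps$.

Fix a line and a sign, and consider the $d$ corresponding end types. By a \emph{parabolic bundle} we mean a vector bundle on this line with a flag in each fibre over $D$, having at most $p_\eps$ steps if $\eps$ is dead. After a twist, we view it as a sum of blocks $P_n$ or $I_n$, according to the sign. The two signs are treated in the same way, with subobjects and quotients interchanged. We write the arguments for the sign $+$.

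Parabolic bundles are vector bundles on weighted projective lines. We use three facts about them \cite{CBKac,GL,LM}.
\begin{itemize}
\item With at most two weighted points, they are sums of line bundles.
\item For domestic weights, the indecomposables have rank at most $6$.
\item For tubular weights and rational slopes $\mu<\mu'$, there are non-zero maps between semistable bundles of these slopes. All such maps factor through semistable bundles of any intermediate rational slope.
\end{itemize}

\begin{lemma}\label{l:parabolic}
Let $i$ be the number of live types for the given line and sign, and let $V$ be an indecomposable parabolic bundle. Then $i\cdot\rk V\leq2$. Moreover, $\rk V\leq6$ and $w(V)=1$. In particular, there are at most $4s$ live types altogether.
\end{lemma}

\begin{proof}
At each dead type, attach to $V$ a sum of one-ended objects which produces the given flag, using Lemma~\ref{l:local}(1). At each live type, attach $\rk V$ copies of a connector by one of its ends, which for a double is the quotient end. Put the given flag on the other ends of these copies.

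We obtain a flagged partial gluing with $i\cdot\rk V$ ends. An endomorphism acts modulo $t$ by the same matrix on both ends of the copies of a connector. So it induces a parabolic endomorphism of $V$, and it has a single eigenvalue. The object is therefore indecomposable, and Lemma~\ref{l:two} gives $i\cdot\rk V\leq2$. Taking $\rk V=1$ shows $i\leq2$.

Suppose $i=0$ and $\rk V>6$. Then the weights are not domestic, so the $p_\eps$ dominate a tubular weight type. Consider the sums of semistable bundles of that type with slopes in a short interval far to the right. No non-zero map between them is divisible by $f^c$. By Lemma~\ref{l:local}(1), they form a full subcategory of $\Gl(\calK)$. The maps between different slopes form a non-zero idempotent ideal in its radical, contradicting $\fr_\infty=0$.

Finally, suppose $V=V_1\oplus V_2$ as a bundle, with both summands non-zero, and that the degrees in $V_1$ exceed those in $V_2$ by at least $d$. In each fibre over $D$, choose a complement of $V_1$ compatible with the flag. These complements are the fibres of the graph of one map $V_2\to V_1$, so $V$ decomposes. Hence consecutive levels differ by less than $1$, and $w(V)=1$.
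\end{proof}

A \emph{simple link} is a special series together with two of its end types, the \emph{entry} and the \emph{exit}, which are distinct. A \emph{folded link} is a series $P_n$ or $I_n$ together with one of its end types, serving as entry and exit, and two further dead types of the series with $p_\eps\geq2$.

A \emph{route} with $q\geq0$ links is a sequence
\[y_0,\ \ell_1,\ y_1,\ \dots,\ \ell_q,\ y_q\]
of indecomposable flagged objects $y_i$ of $\calK$ and links $\ell_i$. The entry of $\ell_i$ is matched with an end of $y_{i-1}$, and its exit with an end of $y_i$. Matched ends have the same type, and no end is matched twice. The unmatched ends of $y_0$ and $y_q$ are the \emph{ends of the route}. Routes can be reversed, and they can be joined by links. We also consider routes which are infinite to the right.

\begin{lemma}\label{l:route}
There is no infinite route, and every route has at most $4s+1$ links. If there is a route with $q\geq1$ links, then every power of $\fr_{q-1}$ contains a map which is non-zero modulo $t$.
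\end{lemma}

\begin{proof}
Take a route with $1\leq q\leq\infty$ links. If $q=1$, we may assume that the link is simple. Let $\nu=(n_1<\dots<n_p)$ be a sequence of allowed levels which are multiples of $c$. Here $p=q$ if $q$ is finite, and $p\geq2$ otherwise.

We define an object $Z(\nu)$ of $\Gl(\calK)$. For $\ell_i$, take the block of level $n_i$ in its series, or two copies of it if $\ell_i$ is folded. Attach the connectors $y_1,\dots,y_{p-1}$ as the route prescribes. The line of a double goes to the later of its two blocks, in the order at $\eps$. At each of the two dead types of a folded link, attach two non-isomorphic one-ended objects. A folded link thus involves three decompositions of $k^2$ into lines, and we choose the six lines distinct. Cap all remaining ends.

We claim that $Z(\nu)$ is indecomposable. By (T1), an endomorphism preserves the flags given by the order of the blocks. For these flags, the attached objects are indecomposable summands. By (T3), the endomorphism acts modulo $t$ on all ends of $\ell_i$ by one matrix $g_i$. Suppose $\ell_i$ is folded. Each of its three decompositions belongs to two non-isomorphic flagged summands, so $g_i$ preserves one line from each. Hence every $g_i$ is a scalar. The connectors have local endomorphism rings, so these scalars agree. This proves the claim. The objects $Z(\nu)$ are pairwise non-isomorphic, since their blocks differ.

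Order the sequences lexicographically, comparing $i$th entries by the order of the blocks at the entry of $\ell_i$. Suppose $\nu<\nu'$ first differ at $i$. Let $\varphi_{\nu'\nu}\colon Z(\nu)\to Z(\nu')$ be the identity on the objects attached to $\ell_1,\dots,\ell_{i-1}$ or to the entry of $\ell_i$, and zero on the others. By (T1) this is a morphism. It is radical and non-zero modulo $t$, and $\varphi_{\nu''\nu'}\varphi_{\nu'\nu}=\varphi_{\nu''\nu}$.

Let $q$ be finite and $i<q$. Between $\nu$ and $\nu'$ there are arbitrarily many sequences which pairwise first differ at $i+1$. They are obtained by continuing the first $i$ entries of $\nu$, or those of $\nu'$, with large levels. By descending induction, $\varphi_{\nu'\nu}\in\fr_{q-i}$. Varying $n_1$ proves the last assertion.

Let $q=\infty$. Allow three values for each $n_i$, and take the sequences which stop at their first middle value. They are densely ordered. So the maps $\varphi_{\nu'\nu}$ lie in $\fr_\infty$, a contradiction.

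If two links of a route had the same entry type, repeating the part between them would give an infinite route. The entries of $\ell_2,\dots,\ell_q$ are live, so $q\leq4s+1$.
\end{proof}

Theorem~\ref{t:routes} follows from Lemma~\ref{l:route} and the next proposition.

\begin{proposition}
Let $y$ be an indecomposable flagged object of $\calK^j$, and let $L$ be the sum of its blocks. There is a route whose ends have the same types as those of $y$, and whose number $q$ of links is such that $L$ has at most $6q$ blocks and $w(L)\leq q$.
\end{proposition}

\begin{proof}
For $j=0$, take $y$ itself. Assume the claim for $j$, and let $y=(X,V)$ belong to $\calK^{j+1}$. We may assume $V\neq0$.

Regard $X$ as a flagged object of $\calK^j$ with additional subquotients $T_\eps V$, which we call active. The endomorphisms of $y$ are those of $X$ whose active part has the form $T\gamma$. Every non-zero summand of $X$ has an active end, since otherwise it would split off from $y$. By induction, each indecomposable flagged object of $\calK^j$ has a route. We will join these routes, adding one link for each block of $V$, or a single link when $V$ has at most six blocks and $w(V)=1$. This suffices, as $w$ is subadditive.

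\textit{Case $(1)$: the series is $J_n(\lambda)$.}
Since there is no infinite route, no connector of $\calK^j$ has ends of both types $(\lambda,\pm)$. For the same reason, at most one of these types has doubles. So $X=X'\oplus X''$, where $X'$ carries the active ends of one type, and $X''$ those of the other type, which has no doubles.

Let $A'$ and $A''$ be lifts of the active parts to $R$. A minimal free presentation of $V$ over $R$ identifies $KA'$ with $KA''$. Every endomorphism of this space preserving both lattices induces an endomorphism of $V$, with the corresponding action on $TV$. By Lemma~\ref{l:local}(1), the endomorphisms of $X''$ give the full stabiliser of a $t$-periodic chain of lattices through $A''$.

By the Bruhat decomposition over $K$, there is a basis $v_1,\dots,v_m$ of $A'$ such that all lattices of this chain have the form $\bigoplus_it^{e_i}Rv_i$. Since they form a $t$-periodic chain, we can number the basis so that always $e_1\leq\dots\leq e_m$. Refine the flag of $X'$ by the spans of $v_1,\dots,v_i$.

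An idempotent of the refined object lifts to a triangular idempotent of $A'$. This preserves the chain, so it extends to an endomorphism of $y$. Hence the refined object $X'$ is indecomposable, and $m\leq2$. The object $X''$ has $m$ indecomposable summands. Join their routes to that of $X'$ by $m$ simple links.

In the remaining cases the series is $P_n$ or $I_n$. Since there is no infinite route, no connector of $\calK^j$ has ends of two different types of the series, and at most one of these types has doubles. So $X=\bigoplus_\lambda X^\lambda$, where $X^\lambda$ carries the active ends at $\lambda$. If the type at $\lambda$ is dead, then by induction the summands of $X^\lambda$ are one-ended objects of $\calK$. They contain no blocks and no ends of $y$, so the route need not pass through them.

\textit{Case $(2)$: no type of the series has doubles.}
By Lemma~\ref{l:local}(1), $V$ is a parabolic bundle whose endomorphisms all extend to $y$. So it is indecomposable, and Lemma~\ref{l:parabolic} applies. If there is no live type, take one simple link between two caps. If $\rk V=1$, there are at most two live types. Take a simple link through them, and attach the routes of the corresponding $X^\lambda$.

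Otherwise $\rk V=2$ and there is exactly one live type, say at $\lambda$. At least three flags of $V$ are non-trivial, so there is a folded link at $\lambda$. Use it to join the routes of the two summands of $X^\lambda$.

\textit{Case $(3)$: there is a double at $\lambda$.}
The type at $\lambda$ is live, by induction. We claim that at most one other type of the series is live or has $p_\eps\geq2$. Otherwise, a trivial bundle of rank two with three distinct lines is an indecomposable parabolic bundle. By Lemma~\ref{l:parabolic}, the two other types are dead. So there is a folded link at $\lambda$, and with the route of the double it gives an infinite route. This proves the claim. Let $\mu\neq\lambda$ be the point of the exceptional type, or any other point of $D$ on this line if there is none.

Apply Lemma~\ref{l:local}(2) to $X^\lambda$, with $A$ the completed stalk of $V$ at $\lambda$. Let $V'\subseteq V$ be the bundle with stalk $A'$ at $\lambda$ which agrees with $V$ elsewhere. With the flag at $\mu$ from Lemma~\ref{l:local}(1), it is a sum of parabolic line bundles. These are totally preordered by the existence of a map, and the maps can be chosen non-zero at $\lambda$. So there is a full flag in $A'$ such that every triangular endomorphism of $A'/tA'$ extends to a parabolic endomorphism of $V'$.

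Refine $X^\lambda$ by this flag. Take an idempotent of the refined object, lifted to a triangular idempotent $e\in\Gamma$. Choose a parabolic endomorphism $\gamma$ of $V'$ with $\gamma\equiv e$ modulo $t\End A'$. Then the stalk of $\gamma$ at $\lambda$ lies in $\Gamma$. So $\gamma$ preserves $V$ and extends to an endomorphism of $y$. This forces $e=0$ or $e=1$.

Hence the refined object $X^\lambda$ is indecomposable, and $\rk V\leq2$. Join its route to those of the summands of $X^\mu$ by $\rk V$ simple links.
\end{proof}

\section{The number of blocks}

From now on, $\Lambda$ is representation-infinite and $\KGdim\Lambda$ is defined. By Lemma~\ref{l:rad} and Proposition~\ref{p:gap}, Theorem~\ref{t:routes} applies to every $\calK_n$. For the moment, $G_1,\dots,G_s$ is still any finite set of generic modules.

Consider the functors $T_\eps$ for $c=1$. They are filtered by the order of the blocks. Remove the finite length subfunctor and quotient belonging to the blocks of level $\leq n$, sum over $\eps$, and compose with $\Phi$. This gives $E_n\in\calC$. Each special block of $\Phi M$ of level $>n$ contributes $2$ or $d$ to $\dim E_n(M)$, and the other blocks contribute nothing. Define $E$ in the same way, removing only the blocks in $\add Y$. For $n\geq a$, the functor $E_n$ is a subquotient of $E$, and $E(G_i)=0$.

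The next lemma deals with modules which have no gap.

\begin{lemma}\label{l:estimate}
There is a constant $C$ such that, for all $n\geq6a$ and all indecomposable $M$,
\[\dim E_n(M)\leq C\bigl(1+\dim E_{n-c}(M)-\dim E_{n+c}(M)\bigr).\]
\end{lemma}

\begin{proof}
We may assume that $\ov M$ is special. Use Proposition~\ref{p:surgery} to raise all levels $>n$ by $c$, with the identification (T2). The resulting module $M'$ has a gap at $n$. By Theorem~\ref{t:routes}, each of its indecomposable summands has at most $6(4s+1)$ blocks of level $>n$. So we are done if every non-null indecomposable summand has a level in $(n-c,n+2c]$.

Let $M_1'$ be a non-null indecomposable summand with no such level. Let $M_1$ be obtained from it by lowering the levels $>n$ by $c$. The inclusion and the projection of $M_1'$ give realisable maps between $T\ov{M_1}$ and $T\ov M$. Both have the form $T\gamma$. Indeed, the components between levels $\leq n$ are unchanged, those between levels $>n$ are covered by (T2), and the others by (T1).

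By Lemma~\ref{l:real}, $\ov M$ has a liftable endomorphism acting on $T\ov M$ as a projection onto $T\ov{M_1}\neq0$. By (L3), this projection is the identity. So $\ov{M'}=\ov{M_1'}$, and $\dim E_n(M)$ is bounded.
\end{proof}

\begin{lemma}\label{l:point}
Let $U$ be a point with $E_n(U)=0$, where $n\geq a$. Then $\Phi U=S\oplus N$, where $S$ is a sum of special blocks of level $\leq n$ and $TN=0$. If $N\neq0$, then $U$ is a summand of $\Psi N$ and $E(U)=0$. This is the case when some $G_i$ lies in the closure of $U$.
\end{lemma}

\begin{proof}
The module $\Phi U$ is pure-injective, hence the pure-injective hull of a sum of points. The Pr\"ufer and adic modules at $D$ are excluded by $E_n(U)=0$. This gives the decomposition. If $G_i$ lies in the closure of $U$, then $Q_i$ lies in the closed set defined by $\Phi U$, so $N\neq0$.

The functors in $\calB_1$ used in the proof of Lemma~\ref{l:theta} vanish on the non-special blocks, hence on $N$. So $\theta\colon\Psi'N\to\Psi N$ is defined. Let $g$ be the composite $U\to\Psi'N\to\Psi N\to U$. Then $\Phi g$ is the projection onto $N$, modulo maps factoring through $\Add Y$. If $N\neq0$, then $N\notin\Add Y$, so $1-g$ is not invertible. As $\End U$ is local, $g$ is invertible. It follows that $S\in\Add Y$.
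\end{proof}

Let $\rho\colon\calC\to[0,\infty]$ be additive on short exact sequences. Its \emph{support} consists of the points $U$ such that $F(U)\neq0$ implies $\rho(F)>0$.

\begin{lemma}\label{l:rho}
Suppose that $\rho(E)=1$ and that $\rho(E_n)\leq C(\rho(E_{n-c})-\rho(E_{n+c}))$ for large $n$. Then some point in the support of $\rho$ has no $G_i$ in its closure.
\end{lemma}

\begin{proof}
The sequence $\rho(E_n)$ decreases, so the inequality forces it to tend to $0$. Choose a subquotient $F$ of $E$ with $\rho(F)>0$ and $F\in\calC_\alpha$, where $\alpha$ is minimal. We may assume that $F$ is simple modulo $\calC_{<\alpha}$. Let $U$ be the corresponding point.

If $F'(U)\neq0$, then by (Z2), $F'$ has a subquotient isomorphic to $F_1/F_0$, where $F_0\subseteq F_1\subseteq F$ and $F_0,F/F_1\in\calC_{<\alpha}$. Hence $\rho(F')\geq\rho(F)$. So $U$ lies in the support, and $E_n(U)=0$ for large $n$. Since $E(U)\neq0$, Lemma~\ref{l:point} gives the claim.
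\end{proof}

\begin{proposition}\label{p:bounded}
There are only finitely many generic modules. If $G_1,\dots,G_s$ are all of them, then the number of blocks of $\ov M$ is bounded for indecomposable $M$.
\end{proposition}

\begin{proof}
Suppose there are infinitely many generic modules. Let $\alpha$ be minimal such that only finitely many have rank $\geq\alpha$, and take these as $G_1,\dots,G_s$. Choose a non-principal ultrafilter $\calU$ on the generic modules which contains, for each $\beta<\alpha$, the set of those of rank $\geq\beta$. The limits of $\calU$ form a non-empty closed set $Z$. By (Z2), all its points have rank $\geq\alpha\geq1$. By (Z3), each of them has some $G_i$ in its closure.

Let $G$ be generic, different from the $G_i$, with $E(G)=0$. In the notation of Lemma~\ref{l:point}, $N$ is endofinite, hence a sum of blocks and copies of the $Q_i$. So $G$ is not a summand of $\Psi N$. Therefore $N=0$ and $\Phi G\in\Add Y$. This last condition defines a closed set containing no $G_i$, so it fails for $\calU$-almost all $G$. We can therefore define
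\[\rho(F)=\lim_{\calU}\frac{\dim_{k(x)}F(G)}{\dim_{k(x)}E(G)}.\]
Apply Lemma~\ref{l:estimate} to the modules in \eqref{e:generic}, and let $q\to\infty$. This shows that $\rho$ satisfies the hypothesis of Lemma~\ref{l:rho}. But its support lies in $Z$, a contradiction.

Now let the $G_i$ be all the generic modules. Suppose there are indecomposables $M_j$ with $\dim E(M_j)\to\infty$. Let $\rho(F)$ be a non-principal ultralimit of $\dim F(M_j)/\dim E(M_j)$. It satisfies the hypothesis of Lemma~\ref{l:rho}. It vanishes on the simple functors, so its support consists of infinite dimensional points. Each has a generic module in its closure by (Z3), which is again a contradiction.
\end{proof}

\section{The Krull--Gabriel dimension and the radical}

Let $G_1,\dots,G_s$ be all the generic modules; we have $s\geq1$ by (Z3). Also by (Z3), for each $n$ there are only finitely many indecomposables $M$ with $\ov M$ special of levels $\leq n$. These include the null ones.

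Call a set of special blocks \emph{$n$-separated} if their levels exceed $n$ and differ pairwise by more than $n$. Let $r(D)$ be the largest integer such that, for every $n$, there is an indecomposable $M$ for which $\ov M$ has $r(D)$ blocks forming an $n$-separated set. It exists by Proposition~\ref{p:bounded}, and $r(D)\geq1$ by Lemma~\ref{l:occur}.

\begin{lemma}\label{l:lower}
We have $r(D)\leq4s+1$, and no power of $\fr_{r(D)-1}$ annihilates $E$.
\end{lemma}

\begin{proof}
Take an indecomposable $M$ with an $n'$-separated set of $r(D)$ blocks, where $n'$ is very large. The number of its blocks is bounded, so $M$ has a gap at some $n$ with $6a\leq n<n'$. Its image $(X,L)$ in $\Gl(\calK_n)$ is indecomposable, and $w(L)\geq r(D)$.

Theorem~\ref{t:routes} gives $r(D)\leq q\leq4s+1$. It also gives maps in all powers of $\fr_{q-1}\subseteq\fr_{r(D)-1}$ which are non-zero modulo $t$. By Proposition~\ref{p:gap}, they lift to the same ideals of $\mod\Lambda$. The lifts act non-trivially on $E_n$, hence on $E$.
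\end{proof}

Let $\calS_D$ be the Serre subcategory of functors vanishing on the generic modules, on the null modules, and on $\Psi N$ for all non-special blocks $N$. If $F\in\calS_D$ and $F(M)\neq0$ with $M$ indecomposable, then $\ov M$ is special. We say that $F\in\calS_D$ has \emph{depth $\leq j$} if, for some $n$, no such $\ov M$ has an $n$-separated set of $j+1$ blocks.

\begin{lemma}\label{l:upper}
If $F\in\calS_D$ has depth $\leq j$, then $F\in\calC_j$.
\end{lemma}

\begin{proof}
For $j=0$, the functor $F$ is non-zero on only finitely many indecomposables. Let $j>0$, and take $n\geq6a$ as in the definition of depth.

Consider the indecomposables $M$ with a gap at $n$ and $L\neq0$, where $\ov M=S\oplus L$ as in Section~\ref{s:cut}. Use Proposition~\ref{p:surgery} to replace each block of $L$ by the block of level $n+c$ in the same series. Discard null summands, and call the result $M^0$. By Proposition~\ref{p:bounded}, there are only finitely many possibilities for $M^0$. This divides the modules $M$ into finitely many classes.

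Suppose $M^0\cong M'^0$. Then $L$ and $L'$ have equally many blocks in each series. We also obtain a triangular isomorphism $\varphi\colon T\ov M\to T\ov{M'}$, which is realisable together with its inverse. Its component $TS\to TS'$ comes from an isomorphism $S\cong S'$.

Let $M''$ be obtained from $M$ by replacing $L$ with $L'$ along the component $TL\to TL'$ of $\varphi$. The induced map $T\ov{M''}\to T\ov{M'}$ is triangular and has the identity as its component on $TL'$. By (G), it comes from an isomorphism $\ov{M''}\cong\ov{M'}$. So $M''\cong M'$ up to null summands.

Let $F'$ be a subquotient of $F$. Then $F'\Psi\in\calB_1$ has eventually constant dimension along each series. Proposition~\ref{p:surgery}(2) now gives $\dim F'(M)=\dim F'(M')$, provided all levels of $L$ and $L'$ are large.

Thus each class in which the least level of $L$ is unbounded defines an additive function, with non-negative integer values, on the subquotients of $F$. Let $\chi$ be the sum of these finitely many functions.

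Suppose $\chi(F')=0$. Then there is $\ell\geq n+c$ with the following property: if $M$ is indecomposable, $F'(M)\neq0$, and $\ov M$ has a level $>n$, then $\ov M$ has a level in $(n,\ell]$. So $\ov M$ has no $(\ell+n)$-separated set of $j$ blocks. Hence $F'$ has depth $\leq j-1$, and $F'\in\calC_{j-1}$ by induction. It follows that $F$ has length at most $\chi(F)$ modulo $\calC_{j-1}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $r$ be the maximum of $r(D)$ over all allowed $D$. By Lemma~\ref{l:lower}, we have $1\leq r\leq4s+1$. We show that $\KGdim\Lambda=r+1$, and that $\fr_r$ is non-zero and nilpotent.

Let $\calS$ be the category of functors vanishing on all generic modules. Each $F\in\calS$ has a finite filtration whose factors are simple or vanish on the null modules. By Lemma~\ref{l:J}, the latter factors lie in $\calS_D$ for large $D$. They have depth $\leq r$, so $\calS\subseteq\calC_r$ by Lemma~\ref{l:upper}. Every object of $\calC/\calS$ has finite length. Hence $\calC=\calC_{r+1}$.

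Now choose $D$ with $r(D)=r$. By Lemmas~\ref{l:rad} and~\ref{l:lower}, we have $E\notin\calC_{r-1}$. Since $E\in\calS$, it follows from (Z2) that $\calC\neq\calC_r$. Thus $\KGdim\Lambda=r+1$.

By Lemma~\ref{l:lower}, all powers of $\fr_{r-1}$ are non-zero. A non-zero ideal contains a non-zero map $\Lambda\to\Lambda^*$, and $\Hom(\Lambda,\Lambda^*)$ is finite dimensional. So $\fr_r\neq0$.

It remains to prove nilpotency. Choose $n\geq a$ such that no indecomposable module has an $n$-separated set of $r+1$ blocks. Let $Y_n$ be the sum of the special blocks of level $\leq n$. For a block $X\notin\add Y_n$, let $F_X\in\calB$ be the simple functor at $X$. If $X$ is special, then $F_X\Phi$ lies in $\calS_D$ and has depth $\leq r-1$. If $X$ is non-special, then $F_X\Phi$ has finite length. In both cases $F_X\Phi\in\calC_{r-1}$.

Let $g\colon M\to M'$ lie in $\fr_r$, so that $g$ annihilates $\calC_{r-1}$. For each $m$, the functor
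\[\Hom_B(\Phi M,-)/(\rad_B^m+[Y_n])\]
has finite length, with composition factors $F_X$ as above. So it is annihilated by $\Phi g$. This shows that $\Phi g\in\rad_B^\omega+[Y_n]$. Since $(\rad_B^\omega)^3=0$, we get $\Phi(\fr_r^3)\subseteq[Y_n]$.

Choose $F\in\calB$ vanishing on $Y_n$ and on no $Q_i$. Then $\fr_r^3$ annihilates $F\Phi$, and $F\Phi$ vanishes on no generic module. So $F\Phi$ and $\calS$ generate $\calC$ as a Serre subcategory. By Lemma~\ref{l:rad}, each functor in $\calS$ is annihilated by a power of $\fr_r$. Hence so is the forgetful functor, and $\fr_r$ is nilpotent.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

A tame algebra is domestic if and only if it has finitely many generic modules \cite[\S5]{CB}. So what remains of Prest's conjecture is the assertion that $\KGdim\Lambda$ is defined for every domestic algebra. What remains of Schr\"oer's conjecture is the assertion that it is defined whenever some $\rad^{\omega n}$ vanishes. We prove neither. Sections~\ref{s:pencil} and~\ref{s:cut} apply to all tame algebras, and Section~\ref{s:routes} needs only $\fr_\infty=0$. The full hypothesis enters afterwards, through (Z2) and (Z3). Property (Z3) is a relative form of the second Brauer--Thrall conjecture; compare the work of Schlegel \cite{Schlegel}.

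For a domestic string algebra, the formula of \cite{LPP} gives $\KGdim\Lambda\leq2s+1$. It would be interesting to know whether this bound can replace $4s+2$ in general.

\end{document}
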